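\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\les}{\lessapprox}

\begin{document}
\title[The dispersion threshold for KP-I equations]{Global well-posedness in $L^2$ for dispersion-generalized KP-I equations: the sharp threshold for a weakly Lipschitz flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much dispersion a KP-I equation on $\R^2$ needs to generate a weakly Lipschitz flow on $L^2$. Let $\alpha$ be the dispersion parameter, so that $\alpha=2$ is the KP-I equation and $L^2$ is subcritical for $\alpha>\frac43$. For $\frac{22}{13}<\alpha\leqslant\frac52$ we prove global well-posedness for all real data in $H^{s,0}$, $s\geqslant0$, with Lipschitz dependence in $\dot H^{-1/2,0}$. For $\frac43<\alpha<\frac{22}{13}$ we prove that Lipschitz dependence on small $L^2$ balls fails in every weighted Fourier $L^2$ norm. The threshold is caused by low-frequency waves that trap a high-frequency packet and make it radiate. A stopping time argument shows that nothing worse can happen.
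\end{abstract}
\maketitle

\section{Introduction and main results}

This paper concerns real-valued solutions of the dispersion-generalized Kadomtsev--Petviashvili I equation
\begin{equation}\label{eq}
\partial_tu-D_x^\alpha\partial_xu-\partial_x^{-1}\partial_y^2u=u\partial_xu,\qquad u(0)=u_0,\qquad (t,x,y)\in\R\times\R^2,
\end{equation}
where $D_x^\alpha$ has symbol $|\xi|^\alpha$. We measure data in the norms
\[
\|f\|_{H^{s,0}}=\|\la\xi\ra^s\hat f\|_{L^2_{\xi,\eta}},\qquad \|f\|_{\dot H^{s,0}}=\||\xi|^s\hat f\|_{L^2_{\xi,\eta}},
\]
and write $H^{\infty,0}=\bigcap_sH^{s,0}$. Smooth solutions conserve the $L^2$ norm. The symmetry
\begin{equation}\label{scaling}
u\mapsto N^{-\alpha}u(N^{-\alpha-1}t,N^{-1}x,N^{-1-\alpha/2}y)
\end{equation}
multiplies this norm by $N^{-\beta}$, where $\beta=\frac{3\alpha}4-1$. So $L^2$ is subcritical exactly when $\alpha>\frac43$.

For the KP-II sign, subcriticality is enough: global well-posedness in $L^2$ was proved by Bourgain \cite{Bo} for $\alpha=2$ and by Hadac \cite{Ha} down to $\alpha>\frac43$. For \eqref{eq} the resonant interaction of a high and a low frequency rules out Picard iteration. This was found by Molinet--Saut--Tzvetkov \cite{MST02} for $\alpha=2$ and extended in \cite{LPS,SS,KSS} to all $\alpha<\frac52$; see also \cite{KT}. Ionescu--Kenig--Tataru \cite{IKT} introduced short-time Fourier restriction spaces and solved the KP-I equation globally in the energy space. In $H^{s,0}$, local well-posedness for $\alpha=2$ was obtained for $s\geqslant1$ in \cite{GPW}, for $s>\frac34$ in \cite{GM}, and for $s>\frac12$ by Guo \cite{Guo} and Kinoshita--Sanwal--Schippa \cite{KSS}.

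Our starting point is the work of Sanwal--Schippa \cite{SS}. They combined short-time spaces with the nonlinear Loomis--Whitney inequality and proved local well-posedness for $s>5-2\alpha$ if $2<\alpha\leqslant\frac52$, and global well-posedness in $L^2$ if $\frac52<\alpha<4$. The first result was improved in \cite{KSS}. For $\alpha<2$, Linares--Pilod--Saut \cite{LPS} require more than $2-\frac\alpha4$ derivatives in $x$ and some regularity in $y$. None of these works reaches $L^2$ for any $\alpha\leqslant2$.

We ask how much dispersion is really needed in $L^2$. The answer lies strictly between the scaling exponent $\frac43$ and the KP-I exponent $2$.

\begin{theorem}\label{thm:main}
Let $\frac{22}{13}<\alpha\leqslant\frac52$ and $s\geqslant0$. Every real $u_0\in H^{\infty,0}$ has a unique global smooth solution. For each $T>0$, the map $u_0\mapsto u$ extends uniquely to a continuous map from real $H^{s,0}$ to $C([-T,T];H^{s,0})$. The resulting functions solve \eqref{eq} and conserve the $L^2$ norm. If $\|u_0\|_{L^2},\|v_0\|_{L^2}\leqslant R$, then, with $C=C(\alpha,s,R)$,
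\begin{align}
\|u(t)\|_{H^{s,0}}&\leqslant Ce^{C|t|}\|u_0\|_{H^{s,0}},\notag\\
\|u(t)-v(t)\|_{\dot H^{-1/2,0}}&\leqslant Ce^{C|t|}\|u_0-v_0\|_{\dot H^{-1/2,0}}.\label{lip}
\end{align}
\end{theorem}

Together with \cite[Corollary 1.4]{SS} this gives the following.

\begin{corollary}
Equation \eqref{eq} is globally well-posed in $L^2(\R^2)$ for $\frac{22}{13}<\alpha<4$.
\end{corollary}

For a quasilinear equation, a Lipschitz bound in a weaker norm such as \eqref{lip} takes the place of smooth dependence on the data. Our second result says that no such bound survives below $\frac{22}{13}$, whichever weight is used.

\begin{theorem}\label{thm:sharp}
Let $\frac43<\alpha<\frac{22}{13}$. Let $\w(\xi,\eta)$ be smooth and positive on $\{\xi\neq0\}$ and even in each variable. There are no constants $\eps_0,T,C>0$ such that all real data in $H^{\infty,0}$ with $L^2$ norm less than $\eps_0$ have smooth solutions on $[0,T]$, and any two of these satisfy
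\[
\|\w(D)(u(t)-v(t))\|_{L^2}\leqslant C\|\w(D)(u_0-v_0)\|_{L^2},\qquad 0\leqslant t\leqslant T.
\]
\end{theorem}

This covers all spaces $H^{s_1,s_2}$ and $\dot H^{s,0}$. It does not exclude a merely continuous flow for $\alpha<\frac{22}{13}$. We leave that question open, as well as the endpoint. In Theorem \ref{thm:main}, rough solutions are unique as limits of smooth ones.

We explain the exponent. By \cite{IKT,SS}, a wave of frequency $N$ behaves like a free wave for a time $1/K_0$, where $K_0=N^{5-2\alpha}$. Restarting the evolution $K_0$ times is wasteful, however. The low frequencies that perturb the wave travel at a different velocity, so the wave meets each portion of their mass only once. We partition the $(t,y)$ plane into cells whose size depends on how much of this mass is present. A typical trajectory then crosses only $K_0^{1/3}$ cells. Transversality is used a second time to sum the Loomis--Whitney inequality over the cells, at the cost of the square root of this number. The free estimate gains $N^{-\beta}$, so the condition becomes
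\[
N^{-\beta}K_0^{1/6}=N^{(22-13\alpha)/12}\ll1 .
\]
The loss really occurs. Two crossing low-frequency waves can form a potential well that moves with a high-frequency packet. The packet then does not disperse, and it emits low frequencies at a constant rate. This gives Theorem \ref{thm:sharp}.

Several ideas are borrowed. Differences were estimated at regularity $-\frac12$ in \cite{Guo,KSS}. Bilinear estimates for paradifferential flows from interaction Morawetz functionals are due to Ifrim--Tataru \cite{IT1,IT2}; see also Planchon--Vega \cite{PV}. Time partitions adapted to the coefficients of an equation appear in Tataru \cite{Ta}. The trapped packet is modelled on the dromions of Fokas--Santini \cite{FS} for the Davey--Stewartson I equation. We do not use complete integrability.

\subsubsection*{Organization}
Section \ref{sec:not} sets up the paradifferential flows and the function spaces. Theorem \ref{thm:sharp} is proved in Section \ref{sec:sharp}, which is independent of the later sections. Section \ref{sec:res} contains the consequences of transversality, and Section \ref{sec:cells} the stopping time argument. Theorem \ref{thm:main} is proved in Section \ref{sec:wp}.

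\section{Notation and function spaces}\label{sec:not}

\subsection{Fourier variables and parameters}
We write $z=(x,y)$, $\zeta=(\xi,\eta)$ and $\|\cdot\|_*=\|\cdot\|_{\dot H^{-1/2,0}}$. Let
\[
\omega(\zeta)=|\xi|^\alpha\xi+\eta^2/\xi,\qquad U(t)=e^{it\omega(D)},\qquad \Lambda_N=N^{\alpha/2},\qquad \rho_N=(N\Lambda_N)^{-1}.
\]
We call $|\xi|$ the \emph{frequency} and $\lambda=\eta/\xi$ the \emph{slope}. The Galilean symmetry $u\mapsto u(t,x+\kappa y+\kappa^2t,y+2\kappa t)$ adds $\kappa$ to all slopes. It preserves Lebesgue norms and commutes with $\partial_t-i\omega(D)$. We use it freely to change the frame.

Except in Sections \ref{sec:lin} and \ref{sec:sharp}, we assume $\frac{22}{13}<\alpha\leqslant\frac52$. For $N\geqslant1$ we abbreviate $\Lambda=\Lambda_N$ and set
\[
\delta=\frac{13\alpha-22}{100},\qquad K=N^{2\beta-2\delta},\qquad K_0=N^{5-2\alpha},\qquad M_0=(KN^{1-\alpha})^{1/2}.
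\]
The lower bound on $\alpha$ enters through
\begin{equation}\label{numer}
K^3\geqslant N^{2\delta}K_0,\qquad M_0\Lambda^2\geqslant N^\delta\max(K,N^{3\delta}K_0).
\end{equation}
We choose constants $1\gg c_0\gg c\gg\theta$, then $\eps\ll\delta$, then a large $N_0$, and finally a small $\eps_0$. Each is chosen in terms of the previous ones. The notation $A\les B$ means $A\lesssim N^{C\eps}B$, where $C$ depends only on $\alpha$. The letter $p$ denotes an arbitrarily large exponent.

\subsection{Linear estimates and smooth solutions}\label{sec:lin}
Let $g$ have frequency $\sim N$. The $L^4_tL^\infty_y$ estimate for the one-dimensional Schr\"odinger equation, the Cauchy--Schwarz inequality in $\xi$, and interpolation give
\begin{equation}\label{str}
\|U(t)g\|_{L^4_tL^\infty_z}\lesssim N^{3/4}\|g\|_{L^2},\qquad \|U(t)g\|_{L^8_tL^4_z}\lesssim N^{3/8}\|g\|_{L^2}.
\end{equation}
If the slopes of $g$ are $O(\Lambda_N)$, then scaling and the Tomas--Stein theorem give
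\begin{equation}\label{L4free}
\|U(t)g\|^2_{L^4_{t,z}}\lesssim(N/\Lambda_N)^{1/2}\|g\|^2_{L^2}.
\end{equation}
Let $g_1$ have frequency $\lesssim M$, and let $B$ be a bilinear multiplier with symbol bounded by $\mathbf 1_{|\lambda_1-\lambda_2|\geqslant d}$. Then
\begin{equation}\label{bilfree}
\|B(U(t)g_1,U(t)g_2)\|_{L^2_{t,z}}\lesssim(M/d)^{1/2}\|g_1\|_{L^2}\|g_2\|_{L^2}.
\end{equation}
Indeed, $\omega(\zeta_1)+\omega(\zeta-\zeta_1)$ is quadratic in $\eta_1$ with derivative $2(\lambda_1-\lambda_2)$, so the usual Cauchy--Schwarz argument applies. These estimates transfer to the space $X^{0,\frac12+\eps}=U(t)H^{\frac12+\eps}(\R;L^2)$; see \cite{Tao}.

A \emph{smooth solution} is a real $u\in C(I;H^{\infty,0})$ that satisfies Duhamel's formula and has $\partial_x^ju\in L^4_{\rm loc}(I;L^\infty)$ for all $j$. The energy estimate in $x$ and \eqref{str} give
\begin{gather*}
\tfrac d{dt}\|u\|^2_{H^{k,0}}\lesssim\|\partial_xu\|_{L^\infty}\|u\|^2_{H^{k,0}},\\
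\|(u,\partial_xu)\|_{L^4_TL^\infty}\lesssim\|u_0\|_{H^{2,0}}+T^{3/4}\|u\|_{L^4_TL^\infty}\|u\|_{L^\infty_TH^{3,0}}.
\end{gather*}
So the energy method applies for every $\alpha>0$; compare \cite{MST07,SS}. Smooth solutions exist locally, are unique, and continue as long as the $H^{3,0}$ norm is bounded. They depend continuously and differentiably on the data in $H^{\infty,0}$, and the derivative solves
\begin{equation}\label{lineq}
(\partial_t-i\omega(D))w=\partial_x(uw).
\end{equation}

\subsection{Sectors}
Frequencies $M,N$ range over $(1+\theta)^\Z$. A \emph{sector} $a$ consists of a frequency $N_a=N$, a point $\xi_a=\pm N$ and a slope $\lambda_a\in\theta\Lambda_N\Z$. Put
\[
R_a(k)=\{|\xi-\xi_a|\leqslant k\theta N,\ |\lambda-\lambda_a|\leqslant k\theta\Lambda_N\}.
\]
A multiplier is \emph{adapted} to $a$ if its symbol is supported in $R_a(3)$ and, in the frame $\lambda_a=0$, has $(N\partial_\xi)^j(N\Lambda_N\partial_\eta)^k$ derivatives of size $O_{j,k}(1)$. Its kernel is then bounded by a multiple of
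\[
k_a(z)=N\rho_N^{-1}\la N(x+\lambda_ay)\ra^{-p}\la y/\rho_N\ra^{-p}.
\]
Fix a partition of unity $P_N$ in $|\xi|$, and split $P_N=\sum_{N_a=N}P_a$ into adapted multipliers supported in $R_a(1)$. Let $\tilde P_a$ be adapted, equal to $1$ on $R_a(1)$ and supported in $R_a(2)$. All these symbols are real and are chosen symmetrically under $\zeta\mapsto-\zeta$. Let $L^2_a$ be the space of $L^2$ functions with Fourier support in $R_a(2)$.

\subsection{Function spaces}
Let $u$ be a smooth solution on $[0,T]$, with $T\leqslant1$ and $\|u_0\|_{L^2}\leqslant\eps_0$. Let $\gamma$ be smooth and even, supported in $c_0\leqslant|s|\leqslant1/c_0$, and equal to $1$ for $2c_0\leqslant|s|\leqslant1/(2c_0)$. For $N_a=N\geqslant1$ put $\gamma_a=\gamma((\lambda-\lambda_a)/\Lambda)$ and
\[
V_a=\sum_{K/\Lambda^2\leqslant M\leqslant cN}\gamma_a(D)P_Mu,\qquad T_a=\mathbf 1_{[0,T]}(t)\,\tilde P_a\big(V_a\partial_x+\tfrac12\partial_xV_a\big)\tilde P_a .
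\]
Here $\partial_xV_a$ is the derivative of $V_a$. For $N_a<1$ put $T_a=0$. The operator $T_a$ is skew-adjoint. Bernstein's inequality gives $\|\gamma_a(D)P_Mu\|_{L^\infty}\lesssim\eps_0M\Lambda^{1/2}$. Since $N\Lambda^{1/2}\leqslant N^\alpha$, the kernel of $T_a$ satisfies
\begin{equation}\label{kernel}
|T_a(z,z')|\lesssim\eps_0N^{\alpha+1}k_a(z-z'),\qquad\text{and we note that } N^{\alpha+1}\rho_N=\Lambda_N.
\end{equation}
Let $S_a(t)$ be the unitary evolution on $L^2_a$ generated by $i\omega(D)+T_a(t)$, with $S_a(0)=1$.

A \emph{wave of frequency $N$} is a function given in the form
\[
f=\sum_bA_bf_b,\qquad f_b(t)=S_b(t)g_b(t),\qquad \|f\|:=\|(g_b)\|_{H^{\frac12+\eps}(\R;\ell^2L^2)}.
\]
Here $b$ runs over a set of sectors with $N_b=N$, the multipliers $A_b$ are uniformly adapted, and $g_b(t)\in L^2_b$ vanishes for $|t|\geqslant4$. We also allow all the $T_b$ to be replaced by $0$. The class of waves is closed under complex conjugation. A \emph{homogeneous wave} is defined in the same way with $g_b$ independent of $t$, and then $\|f\|=\|(g_b)\|_{\ell^2L^2}$. Fourier inversion of $g_b$ in $t$ writes every wave as
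\begin{equation}\label{super}
f=\int e^{it\sigma}f^\sigma\,d\sigma,\qquad f^\sigma\text{ homogeneous},\qquad\int\|f^\sigma\|\,d\sigma\lesssim\|f\|.
\end{equation}
By \eqref{kernel}, $U(-t)S_b(t)$ is Lipschitz in operator norm. This gives the crude bound
\begin{equation}\label{crude}
\|f\|_{X^{0,\frac12+\eps}}\lesssim\la N\ra^{\alpha+1}\|f\|.
\end{equation}

Now let $(\partial_t-i\omega(D))f=F$ on $[0,T]$, and put $G_a=P_aF-T_aP_af$. Define
\[
\|f\|^2_{Y_N}=\sum_{N_a=N}\Big(\|P_af(0)\|^2_{L^2}+\|\mathbf 1_{[0,T]}S_a^{-1}G_a\|^2_{H^{-\frac12+\eps}(\R;L^2)}\Big).
\]
For a weight $\w(N)$ let $\|f\|^2_{Y^\w}=\sum_N\w(N)^2\|f\|^2_{Y_N}$, and write $Y$ when $\w=1$. Let $\chi_0\in C_c^\infty(-2,2)$ equal $1$ on $[0,1]$. We extend $P_Nf$ to all times by
\begin{equation}\label{ext}
f_N=\chi_0(t)\Big(U(t)P_Nf(0)+\int_0^tU(t-s)\mathbf 1_{[0,T]}P_NF\,ds\Big).
\end{equation}
We have $P_af_{N'}=0$ unless $N'\sim N_a$, and the $a$-th component of \eqref{ext} equals $\chi_0S_a(t)\big(P_af(0)+\int_0^t\mathbf 1_{[0,T]}S_a^{-1}G_a\big)$. So $f_N$ is a wave with $\|f_N\|\lesssim\|f\|_{Y_N}$.

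From Section \ref{sec:res} on we make the bootstrap assumption $\|u\|_Y\leqslant1$. It is closed in Section \ref{sec:end}.

\section{Failure of weak Lipschitz dependence}\label{sec:sharp}

In this section we prove Theorem \ref{thm:sharp}. The notation introduced here is local to the section. Suppose that $\eps_0,T,C$ exist, and let $\Phi_t$ be the flow.

\subsection{Reductions}
We first show that we may take $\w=|\xi|^{-1/2}$. Let $u$ be a small smooth solution. Let $L$ and $L'$ be the evolutions of \eqref{lineq} from $0$ to $t$ and from $t$ to $0$. Let $\mathcal D$ be the space of functions with Fourier transform in $C_c^\infty(\{\xi\ne0\})$. Differentiating the assumed estimate and using Fatou's lemma, we get $\|\w(D)Lw\|_{L^2}\leqslant C\|\w(D)w\|_{L^2}$ on $\mathcal D$. The symmetry $(t,x)\mapsto(-t,-x)$ gives the same bound for $L'$.

The pairing $\int w\,\partial_x^{-1}w'$ of two solutions of \eqref{lineq} is conserved, so
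\[
\int Lw\,\partial_x^{-1}w'=\int w\,\partial_x^{-1}L'w'\qquad(w,w'\in\mathcal D).
\]
By duality, $L$ is also bounded with the weight $(|\xi|\w)^{-1}$. Interpolation between the two weights gives $\|Lw\|_*\leqslant C\|w\|_*$ on $\mathcal D$, and by density on $L^2\cap\dot H^{-1/2,0}$. Integrating along segments of initial data proves the Lipschitz estimate in $\|\cdot\|_*$.

By \eqref{scaling}, for every $N$ this estimate holds with the same $C$ for data of norm less than $\eps_0N^{-\beta}$ and times up to $TN^{\alpha+1}$. Let $Z\in C_tH^{\infty,0}$ be real, with bounded $x$-derivatives, and stay within these limits. Put $\mathcal E(Z)=(\partial_t-i\omega(D))Z-Z\partial_xZ$. Duhamel's formula and Section \ref{sec:lin} give
\[
\|Z(s+\Delta)-\Phi_\Delta Z(s)\|_*\leqslant\int_s^{s+\Delta}\|\mathcal E(Z)\|_*+O_Z(\Delta^{3/2}).
\]
Telescoping $\Phi_{t-s}Z(s)$ over a fine partition of $[0,t]$ yields
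\begin{equation}\label{stab}
\|Z(t)-\Phi_tZ(0)\|_*\leqslant C\int_0^t\|\mathcal E(Z)\|_*.
\end{equation}

Since $\alpha<\frac{22}{13}$, we can fix a small $\vartheta>0$ with $\frac14-\vartheta>\frac{5\beta}{2(\alpha+1)}$. Let $G$ be a large constant, let $h\to0$, and put
\[
A=h^{\frac54-\vartheta},\quad m=A^2h^{-2}=h^{\frac12-2\vartheta},\quad T_0=A^{-2},\quad T_1=GT_0,\quad R=h^{-\vartheta/100}.
\]

\begin{proposition}\label{prop:ex}
There are real functions $V,Z$ on $[0,T_1]$, as smooth as above and with $L^2$ norm $O(m^{1/2})$, such that
\begin{gather*}
\int_0^{T_1}\big(\|\mathcal E(V)\|_*+\|\mathcal E(Z)\|_*\big)\,dt=o(m^{1/2}),\\
\|(Z-V)(0)\|_*\leqslant C_1m^{1/2},\qquad\|(Z-V)(T_1)\|_*\geqslant C_1^{-1}G^{1/2}m^{1/2},
\end{gather*}
where $C_1$ does not depend on $G$.
\end{proposition}

This implies the theorem. For $N=h^{-5/(2\alpha+2)}$ we have $T_1=o(N^{\alpha+1})$ and $m^{1/2}=o(N^{-\beta})$. Thus \eqref{stab} and the Lipschitz estimate give $G^{1/2}\leqslant CC_1^2+o(1)$, which is false for large $G$.

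\subsection{Proof of Proposition \ref{prop:ex}}
Let $\kappa=\sqrt{\alpha+1}$ and use $x+\kappa^2t$ as the new variable $x$. This replaces $\omega$ by $q=\omega-\kappa^2\xi$, and
\[
q(1+\xi,\eta)=-\alpha+\tfrac12\alpha\kappa^2\xi^2+\eta^2+O(|\zeta|^3).
\]
In this proof a hat denotes the Fourier transform in $x$ alone. For small $\xi$ we have $iq(D)=-\frac i\xi(\partial_y^2+k^2)$ with $k=\xi\sqrt{\kappa^2-|\xi|^\alpha}$. If $\chi$ is a function of $y\pm2\kappa t$, and $\partial_y\hat F=\pm ik\hat F$ on the support of $\partial_y\chi$, then
\begin{equation}\label{cut}
[\partial_t-iq(D),\chi]\hat F=\Big(\pm2\Big(\kappa-\frac k\xi\Big)\partial_y\chi+\frac i\xi\partial_y^2\chi\Big)\hat F,\qquad\Big|\kappa-\frac k\xi\Big|\lesssim|\xi|^\alpha.
\end{equation}

\emph{The trap.} Let $v_0$ be the second derivative of a real $C_c^\infty$ function, with $v_0(s)=s^2$ for $|s|\leqslant1$. Let $v$ be $h^2R^2v_0(hx/R)$, smoothly truncated to $|\xi|\leqslant\frac1{100}$. The truncation error is $O(h^p)$. With $\chi\in C_c^\infty$ equal to $1$ on $[-1,1]$, set
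\[
\hat V=\sum_\pm\chi\Big(\frac{y\pm2\kappa t}{4\kappa T_1}\Big)e^{\pm iky}\hat v(\xi).
\]
Then
\begin{equation}\label{Vb}
\|V\|_{L^\infty}+h^{-1}\|\partial_xV\|_{L^\infty}\lesssim R^2h^2,\qquad \|V\|_{L^2}\lesssim R^3h^{3/2}T_1^{1/2}=o(m^{1/2}).
\end{equation}
By \eqref{cut},
\[
\int_0^{T_1}\|(\partial_t-iq(D))V\|_*\lesssim\Big(h^\alpha+\frac R{hT_1}\Big)R^3hT_1^{1/2}=o(m^{1/2}).
\]
By \eqref{Vb} and interpolation,
\begin{equation}\label{VV}
T_1\|\partial_x(V^2)\|_*\lesssim R^5h^4T_1^{3/2}\lesssim R^5h^{\frac14+3\vartheta}=o(m^{1/2}).
\end{equation}
This bounds $\mathcal E(V)$. In the region $|hz|\leqslant R^{1/2}$, $0\leqslant t\leqslant T_1$, the cutoffs equal $1$, and replacing $k$ by $\kappa\xi$ gives
\begin{equation}\label{Vnear}
V=h^2\big(2(hx)^2+2\kappa^2(hy)^2\big)+O(Rh^3).
\end{equation}

\emph{The packet.} Consider the harmonic oscillator and the cubic expression
\begin{gather*}
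H=-\tfrac12\alpha\kappa^2\partial_x^2-\partial_y^2+2x^2+2\kappa^2y^2,\qquad\mathcal N(\Psi)=\Big(\mathcal W(\Psi^2)+\frac{\Psi^2}{2-2^{\alpha+1}}\Big)\Psi,\\
\mathcal W\varrho(x,y)=\frac1{2\kappa}\int\partial_x\varrho(x-\kappa|y-y'|,y')\,dy'.
\end{gather*}
Let $\Psi_0$ be the normalized Gaussian ground state of $H$, with eigenvalue $E_0$. Put $E_1=\la\mathcal N(\Psi_0),\Psi_0\ra$. The equation $(H-E_0)\Psi_1=E_1\Psi_0-\mathcal N(\Psi_0)$ has a real Schwartz solution. With $\Psi=\Psi_0+m\Psi_1$ and $E=E_0+mE_1$ we get
\begin{equation}\label{eig}
E\Psi-H\Psi-m\mathcal N(\Psi)=O(m^2)\quad\text{in }\mathcal S(\R^2).
\end{equation}
Let $\nu=-\alpha+h^2E$. Let $\psi_1$ be $Ae^{i(x+\nu t)}\Psi(hz)$, smoothly truncated to $|\zeta-(1,0)|\leqslant\frac1{100}$, and set
\[
\psi_2=(2i\nu-iq(D))^{-1}\partial_x(\psi_1^2/2),\qquad\psi_3=(3i\nu-iq(D))^{-1}\partial_x(\psi_1\psi_2).
\]
These multipliers are smooth on the relevant supports, since $j\nu-q(j,0)=j-j^{\alpha+1}+O(h^2)$. So $\psi_j$ is $A^je^{ij(x+\nu t)}$ times a bounded family of Schwartz functions of $hz$. The profile of $\psi_2$ is $\Psi^2/(2-2^{\alpha+1})+O(h)$.

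\emph{The radiation.} The density $\varrho=|\psi_1|^2$ does not depend on $t$. Let $\Pi(\xi)$ be a smooth even cutoff, equal to $0$ for $|\xi|\leqslant h^2$ and to $1$ for $|\xi|\geqslant2h^2$. Let $\chi_1$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
\hat W_0=\Pi\,\frac{i\xi^2}{2k}\int e^{-ik|y-y'|}\hat\varrho(\xi,y')\,dy',\qquad W=\chi_1\Big(\frac{|y|-2\kappa t}{T_0}\Big)W_0.
\]
Then $iq(D)W_0+\Pi\partial_x\varrho=0$ and $|\hat W_0|\lesssim m|\xi|\la\xi/h\ra^{-p}$. In particular $W$ obeys \eqref{Vb}, and so $V+W$ obeys \eqref{VV}. For $|y|\geqslant T_0$ we have $\partial_y\hat W_0=-ik\operatorname{sgn}(y)\hat W_0$ up to a rapidly decaying $O(h^p)$ error. Thus \eqref{cut} gives
\[
\int_0^{T_1}\|(\partial_t-iq(D))W-\partial_x\varrho\|_*\lesssim\Big(h^\alpha+\frac{|\log h|}{hT_0}\Big)m^{1/2}+h^{1/2}=o(m^{1/2}).
\]
The term $h^{1/2}$ accounts for $(1-\Pi)\partial_x\varrho$. For $|hz|\leqslant R^{1/2}$ we have
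\begin{equation}\label{Wnear}
W=A^2\mathcal W(\Psi^2)(hz)+O(RhA^2).
\end{equation}

\emph{The approximate solution.} Set $Z=V+W+2\operatorname{Re}(\psi_1+\psi_2+\psi_3)$. The terms of $\mathcal E(Z)$ that involve only $V$, $W$ and $\varrho$ have just been estimated. The products $\psi_1^2$ and $\psi_1\psi_2$ are cancelled by the definitions of $\psi_2$ and $\psi_3$. The first harmonic
\[
(i\nu-iq(D))\psi_1-\partial_x\big((V+W)\psi_1+\bar\psi_1\psi_2\big)
\]
has frequency $\sim1$. By the expansion of $q$, \eqref{Vnear}, \eqref{eig} and \eqref{Wnear}, its norm is $O((R^2h^3+h^2m^2)m^{1/2})$. Since $T_1(R^2h^3+h^2m^2)\to0$, this is acceptable.

What remains are $x$-derivatives of $(V+W)\psi_j$ with $j\geqslant2$, of $\psi_i\psi_j$ and $\psi_i\bar\psi_j$ with $i+j\geqslant4$, and their conjugates. These have bounded frequency. Their contribution is $O(T_1R^2h^2A^2/h)=O(R^2h)$.

Finally, the bound for $\hat W_0$ gives $\int|\xi|^{-1}|\hat W_0(\xi,y)|^2d\xi\lesssim m/T_0$ for all $y$. This proves the upper bound at $t=0$. For $y\geqslant T_0$ the integral is also $\gtrsim m/T_0$, because the Fourier transform of $\Psi_0^2$ is positive. At time $T_1$ we have $W=W_0$ for $T_0\leqslant y\leqslant2\kappa T_1$. Since $W$ and the $\psi_j$ have disjoint frequencies, the lower bound follows. \qed

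\section{Resonance, transversality, and bilinear estimates}\label{sec:res}

\subsection{The resonance function}
Let $\zeta_1+\zeta_2+\zeta_3=0$, with $|\xi_1|\sim M\lesssim N\sim|\xi_2|\sim|\xi_3|$. Since $\sum\xi_i=\sum\xi_i\lambda_i=0$, we have
\begin{equation}\label{slopes}
\lambda_3-\lambda_2=-\frac{\xi_1}{\xi_3}(\lambda_1-\lambda_2),\qquad\lambda_3-\lambda_1=\frac{\xi_2}{\xi_3}(\lambda_1-\lambda_2),
\end{equation}
and
\begin{equation}\label{Omega}
\Omega=\sum\omega(\zeta_i)=\Omega^1-\Omega^2,\qquad\Omega^1=\sum|\xi_i|^\alpha\xi_i,\qquad\Omega^2=\frac{\xi_1\xi_2}{\xi_3}(\lambda_1-\lambda_2)^2.
\end{equation}
Both $\Omega^1$ and $\Omega^2$ have the sign of $\xi_1\xi_2\xi_3$, and $|\Omega^1|\sim M\Lambda^2$.

We use the nonlinear Loomis--Whitney inequality \cite{BCW,BHT} in the form of Kinoshita--Schippa \cite[Theorem 4.3]{KS}, also stated in \cite[Theorem 4.1]{SS}. Let $S_1,S_2,S_3\subset\R^3$ be $C^{1,1}$ graphs over open convex sets. Assume that any triple of unit normals, one from each surface, has determinant at least $D$ in absolute value. If $F_i$ is supported in the vertical $h$-neighbourhood $S_i(h)$, then
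\[
\|F_1*F_2\|_{L^2(S_3(h))}\lesssim h^{3/2}D^{-1/2}\|F_1\|_{L^2}\|F_2\|_{L^2},
\]
with an absolute constant. The next lemma is \cite[Lemma 4.2]{SS} with an arbitrary shift $\sigma$.

\begin{lemma}\label{lem:LW}
Let $N\geqslant1$ and $M\lesssim N$. Let $g_1,g_2,g_3$ have frequencies $\sim M,N,N$ and slopes $O(\Lambda)$, with $|\lambda_1-\lambda_2|\gtrsim\Lambda$ on the supports. For $\sigma\in\R$ and any interval $I$ with $|I|\leqslant1$,
\[
\Big|\int_Ie^{it\sigma}\int\prod_iU(t)g_i\,dz\,dt\Big|\lesssim\log(2N)\,N^{-\beta}(MN)^{-1/2}\prod_i\|g_i\|_{L^2}.
\]
\end{lemma}

\begin{proof}
The time integral is $O(\la\sigma+\Omega\ra^{-1})$, and $|\Omega|\lesssim N^{\alpha+1}$. So it suffices to show that
\[
\iint\mathbf 1_{|\Omega+\sigma|\leqslant h}\prod_i|\hat g_i(\zeta_i)|\,d\zeta_1d\zeta_2\lesssim hN^{-\beta}(MN)^{-1/2}\prod_i\|g_i\|_{L^2}
\]
for all $h$ and $\sigma$. By scaling we may take $N=1$.

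Consider the matrix with rows $(1,\nabla\omega(\zeta_i))$, where $\nabla\omega=((\alpha+1)|\xi|^\alpha-\lambda^2,2\lambda)$. The sum of its rows with coefficients $\xi_i$ is $(0,(\alpha+1)\Omega^1+\Omega^2,0)$. So its determinant has absolute value
\[
2|\lambda_1-\lambda_2|\,|(\alpha+1)\Omega^1+\Omega^2|/|\xi_3|\gtrsim M.
\]
Cut the supports into squares of side $c'M$. On such squares $\nabla\omega(\zeta_1)$ varies by $O(c')$, while $\nabla\omega(\zeta_2)$ and $\nabla\omega(\zeta_3)$ vary by $O(c'M)$ and differ by $O(M)$. For small $c'$, the determinant therefore stays $\gtrsim M$ on each interacting triple of squares. Apply the Loomis--Whitney inequality to $|\hat g_i|$ times the indicator of an $O(h)$-neighbourhood of the graph of $\omega$, with one graph shifted by $\sigma$. This gives the claim on each triple. Each square belongs to $O(1)$ triples, so we can sum.
\end{proof}

\subsection{Interaction Morawetz estimates}
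Let $\psi$ be a wave in a single sector $a$ of frequency $N\geqslant1$, and let $f=\sum A_bf_b$ be a wave of frequency $M\leqslant N$. We work in the frame $\lambda_a=0$. We call the pair \emph{transversal}, with speed $d$ and direction $\ell$, in the following two cases.
\begin{itemize}
\item[(y)] $d\leqslant|\lambda_b|\lesssim d$ for all $b$, where $d\geqslant c^2\Lambda$. Here $\ell(z)=y$.
\item[(x)] $M\leqslant cN$ and $|\lambda_b|\leqslant c_0\Lambda$ for all $b$. Here $d=\Lambda$ and $\ell(z)=x/\Lambda$.
\end{itemize}
Put $r_0=\max((Md)^{-1},\rho_N)$. In both cases $|\ell|\lesssim\rho_M$ on the bulk of $k_b$. For $R\gtrsim\rho_M$ we have the weighted orthogonality
\begin{equation}\label{orth}
\int\la(\ell-s)/R\ra^{-2}\Big|\sum_bA_bF_b\Big|^2dz\lesssim\sum_b\int\la(\ell-s)/R\ra^{-2}|F_b|^2dz.
\end{equation}
Indeed, the weight is comparable to the square of a function of $\ell$ with Fourier support of size $1/R$. After multiplication by this function, the Fourier supports still have bounded overlap. Each $A_b$ is bounded on the weighted space by its kernel bound.

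\begin{lemma}\label{lem:mor}
Let $f,\psi$ be transversal homogeneous waves of norm $1$. For $r\gtrsim r_0$ and $h,h'\in\R$,
\[
\int_\R\iint\la\ell(z-z')/r\ra^{-2}|f(t-h,z)|^2|\psi(t-h',z')|^2\,dz\,dz'\,dt\lesssim r/d.
\]
If $r\gtrsim\rho_M$, the same holds with $\sum_b|f_b|^2$ in place of $|f|^2$.
\end{lemma}

\begin{proof}
We only use skew-adjointness and \eqref{kernel}, so the time shifts play no role. We may assume that $\psi=S_a(t)g$ and that $r$ is a large multiple of $r_0$. We may also replace the exponent $-2$ by $-3$, since $\la s\ra^{-2}\lesssim\sum_{j\geqslant0}4^{-j}\la2^{-j}s\ra^{-3}$.

Let $\Theta_r(s)=(s/r)\la s/r\ra^{-1}$, with derivative $w_r(s)=r^{-1}\la s/r\ra^{-3}$. If an operator $B$ has kernel bounded by $k(z-z')$, Schur's test gives
\begin{equation}\label{schur}
|\la[\Theta_r(\ell-s),B]F,F\ra|\lesssim\Big(\int k\,|\ell|\,\la\ell/r\ra^3dz\Big)\int w_r(\ell-s)|F|^2dz.
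\end{equation}
We call the first factor the moment of $B$.

In case (y), split $f$ into $O(1)$ parts so that all $\lambda_b$ are within $\theta d$ of some $\lambda_*$. Write
\[
\omega=\big(|\xi|^\alpha\xi-\lambda_*^2\xi\big)+2\lambda_*\eta+(\eta-\lambda_*\xi)^2/\xi.
\]
The first term commutes with functions of $y$. Cut off the last term to the region $|\xi|\sim M$, $|\eta-\lambda_*\xi|\lesssim\theta c^{-2}Md$, which contains the Fourier support of $f$. Its moment is then $O(\theta c^{-2}d)$. The same applies to $\psi$, with $\lambda_*=0$. Put $v_f=-2\lambda_*$ and $v_\psi=0$.

In case (x), cut off $\omega$ to $|\xi|\sim M$, $|\eta|\lesssim c_0M\Lambda$. Its moment is $O((c_0^2+c^\alpha)\Lambda)$. On $R_a(3)$, $\omega$ is a constant plus $(\alpha+1)\Lambda^2\xi$ plus a symbol of moment $O(\theta\Lambda)$. Put $v_f=0$ and $v_\psi=-(\alpha+1)\Lambda$.

The constants in these moment bounds depend only on $\alpha$. So in both cases $|v_f-v_\psi|\geqslant d$, and
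\begin{equation}\label{flux}
\frac d{dt}\int\Theta_r(\ell-s)|F|^2=\int(v_F+e)\,w_r(\ell-s)|F|^2+2\operatorname{Re}\int\Theta_r(\ell-s)\bar F\,(\partial_t-i\omega(D))F.
\end{equation}
Here $F$ is $\psi$, $f$ or $f_b$, we set $v_{f_b}=v_f$, and $e$ is a number with $|e|\leqslant d/10$. For $F=\psi$, the last term is a commutator with $T_a$. By \eqref{kernel} and \eqref{schur}, it changes $e$ only by $O(\eps_0\Lambda)$. The same holds for $F=f_b$ if $r\gtrsim\rho_M$.

Suppose that $r\gtrsim\rho_M$. The bounded function $\sum_b\iint\Theta_r(\ell(z-z'))|f_b(z)|^2|\psi(z')|^2$ is then monotone in $t$. Its derivative has size at least $\frac d2\sum_b\iint w_r|f_b|^2|\psi|^2$. This proves the second assertion, and the first follows from \eqref{orth}.

Now let $r<R:=\rho_M$. We apply \eqref{flux} to the bounded function
\[
\iint(\Theta_r-\Theta_R)(\ell(z-z'))\,|f(z)|^2|\psi(z')|^2.
\]
The terms with $w_r$ give the quantity to be estimated. Those with $w_R$ are controlled by the previous case. It remains to treat $(\partial_t-i\omega(D))f=\sum A_bT_bf_b$. We have $|\Theta_r-\Theta_R|\lesssim\la\cdot/R\ra^{-2}$. By \eqref{kernel}, \eqref{orth} and the previous case, the time integral of this term is $O(M^{\alpha+1}R/d)=O(\Lambda_M/d)=O(1)$.
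\end{proof}

Let $f^{<L}$ be the smooth projection of $f$ to modulations $\lesssim L$, and let $f^{\geqslant L}=f-f^{<L}$. For a fixed Schwartz function $k$ with $\int k=1$,
\begin{equation}\label{modproj}
f^{<L}(t)=\int Lk(Lh)\,U(h)f(t-h)\,dh.
\end{equation}

\begin{corollary}\label{cor:bil}
Transversal waves satisfy $\|f\psi\|_{L^2_{t,z}}\lesssim(M/d)^{1/2}\|f\|\|\psi\|$. This remains true if either factor, or both, is projected to modulation $<L$ with $L\gtrsim Md^2$.
\end{corollary}

\begin{proof}
By \eqref{super} we may take homogeneous waves. Apply Bernstein's inequality to $f$ in the variable other than $\ell$. One of the marginals of $|f|^2$ and $|\psi|^2$ in $\ell$ has Fourier support of size $O(1/r_0)$. Hence
\[
\int|f\psi|^2dz\lesssim\frac M{r_0}\iint\la\ell(z-z')/r_0\ra^{-2}|f(z)|^2|\psi(z')|^2,
\]
and Lemma \ref{lem:mor} gives the first claim.

For the second, use \eqref{modproj} and enlarge $r_0$ in the weight to $r=r_0+(|h|+|h'|)d$. The commutator bounds above and Gronwall's inequality show that $U(h)$ and $U(h')$ are bounded for the weight $\la(\ell-s)/r\ra^{-2}$ on the supports in question. So we lose only the factor $r/r_0\lesssim1+L|h|+L|h'|$, which is harmless.
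\end{proof}

\section{The Loomis--Whitney inequality for paradifferential flows}\label{sec:cells}

In this section $N\geqslant N_0$, and $a$ denotes a sector with $N_a\sim N$ and $\lambda_a=O(\Lambda)$.

\subsection{Cells and local masses}
Let $\tau_*=N^{\alpha/2-3}\leqslant\tau\leqslant1/K$. Note that $\tau\Lambda\geqslant N^{2\beta}\rho_N$. A \emph{$\tau$-cell} is a rectangle $Q=I\times J$ in the $(t,y)$ plane with $|I|=\tau$ and $|J|=\tau\Lambda$. We denote the centre of $J$ by $y_Q$ and measure distances in $y$ in units of $\tau\Lambda$. Sums over $Q$ run over a grid of $\tau$-cells covering $|t|\lesssim1$.

Fix a positive Schwartz function $\phi$ whose Fourier transform has small compact support. By Poisson summation we can normalize it so that $\sum_n\phi(y-n)^4=1$. Put
\[
\phi_Q=\phi\Big(\frac{y-y_Q}{\tau\Lambda}\Big),\qquad\varpi_Q=\Big\la\frac{y-y_Q}{\tau\Lambda}\Big\ra^{-2}.
\]
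A function $\chi(y)$ is \emph{adapted} to $Q$ if its Fourier support lies in $|\eta|\lesssim(\tau\Lambda)^{-1}$ and $|\chi^{(j)}|\lesssim(\tau\Lambda)^{-j}\varpi_Q^p$ for all $j$ and $p$.

Let $f$ be a homogeneous wave with slopes $O(\Lambda)$ and frequency $M$, where $(\tau\Lambda^2)^{-1}\lesssim M\lesssim N$. With $R=\max(\tau\Lambda,\rho_M)$, its \emph{local mass} is
\[
m_f(Q)=\frac1\tau\int_I\int\Big(\varpi_Q|f|^2+\frac{\tau\Lambda}R\Big\la\frac{y-y_Q}R\Big\ra^{-2}\sum_b|f_b|^2\Big)dz\,dt.
\]
Clearly
\begin{equation}\label{m1}
m_f(Q)\lesssim\|f\|^2,\qquad\sum_Qm_f(Q)\lesssim\tau^{-1}\|f\|^2,
\end{equation}
and moving $Q$ by a distance $n$ in $y$ changes $m_f(Q)$ by a factor $O(\la n\ra^2)$.

By the commutator bounds in Lemma \ref{lem:mor} and Gronwall's inequality, $U$ and $S_a$ are bounded on $L^2_a$ with the weight $\varpi_Q^p$ over times $O(\tau)$. So if $\psi=A_a\psi_a$ is homogeneous and lies in the sector $a$, then $m_\psi(Q)\sim\int\varpi_Q|\psi_a(t)|^2dz$ for every $t\in I$. For fixed $I$ we also have
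\[
\sum_Q\varpi_Q(y')\la(y-y_Q)/r\ra^{-2}\lesssim\la(y-y')/r\ra^{-2}\qquad(r\geqslant\tau\Lambda).
\]
Thus Lemma \ref{lem:mor}, with $r=\tau\Lambda$ and with $r=R$, gives the key estimate
\begin{equation}\label{m2}
\sum_Qm_f(Q)\,m_\psi(Q)\lesssim\|f\|^2\|\psi\|^2\qquad\text{if }f,\psi\text{ satisfy (y).}
\end{equation}

We now define the mass that can perturb the sector $a$. Let $\mathcal F_a$ be the set of sectors $b$ with $N_b\leqslant cN_a$ and
\[
c_0^2\Lambda_{N_a}+3\Lambda_{N_b}/c_0\leqslant|\lambda_b-\lambda_a|\leqslant\Lambda_{N_a}/c_0^2-3\Lambda_{N_b}/c_0 .
\]
This family is closed in the following sense. If $b=a$ or $b\in\mathcal F_a$, then every sector of frequency at most $cN_b$ that meets the support of $\gamma_b$ belongs to $\mathcal F_a$.

Let $Z_M$ be the part of the wave $u_M$ from \eqref{ext} that comes from the sectors in $\mathcal F_a$. By closedness, $\gamma_b(D)P_Mu=\gamma_b(D)Z_M$ on $[0,T]$ for every such $b$ and every $M\leqslant cN_b$. Using \eqref{super}, define
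\[
\mu_a(Q)^{1/2}=\sum_{(\tau\Lambda_{N_a}^2)^{-1}\leqslant M\leqslant cN_a}\ \int m_{Z_M^\sigma}(Q)^{1/2}\,d\sigma.
\]
There are $O(\log N)$ frequencies in this sum. The bootstrap assumption, \eqref{m1}, \eqref{m2} and Minkowski's inequality give
\begin{equation}\label{mu}
\mu_a(Q)\lesssim(\log N)^2,\qquad\sum_Q\mu_a(Q)\,m_\psi(Q)\les\|\psi\|^2
\end{equation}
for homogeneous $\psi$ in the sector $a$. We call $Q$ \emph{good for $a$} if
\[
(\tau K_0)^{1/2}\mu_a(Q)\leqslant N^{-\delta},
\]
and \emph{bad for $a$} otherwise. By \eqref{mu}, $\tau\leqslant1/K$ and \eqref{numer},
\begin{equation}\label{bad}
\sum_{Q\text{ bad for }a}m_\psi(Q)\les N^\delta(\tau K_0)^{1/2}\|\psi\|^2\leqslant K\|\psi\|^2.
\end{equation}

\subsection{Waves are free on good cells}
Let $\|F\|_{W(I)}$ be the infimum of $\int\|g^\sigma\|_{L^2}d\sigma$ over all representations $F(t)=\int e^{it\sigma}U(t)g^\sigma d\sigma$ on $I$. We use the same notation for $\ell^2$-valued functions. The free estimates \eqref{L4free} and \eqref{bilfree} and Lemma \ref{lem:LW} extend to $W(I)$ by superposition.

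For $t_0\in I$ let $\mathcal IF=\int_{t_0}^tU(t-s)F(s)\,ds$. On $I$, the function $(e^{it\sigma}-e^{it_0\sigma})/\sigma$ agrees with one whose Fourier transform has total mass $O(\min(\tau,|\sigma|^{-1}))$. Hence
\begin{equation}\label{duh}
\|\mathcal IF\|_{W(I)}\lesssim\int\min(\tau,|\sigma|^{-1})\Big\|\int_Ie^{-is\sigma}U(-s)F\,ds\Big\|_{L^2}d\sigma\lesssim\tau^{1/2}\|F\|_{L^2(I\times\R^2)}.
\end{equation}

\begin{lemma}\label{lem:pert}
Let $b$ run over sectors of a fixed frequency $M$, where $1\leqslant M\lesssim N$. Let $Z$ have frequency $\sim M'\leqslant cM$. Let $T_b[Z]$ be the operator $T_b$ with $V_b$ replaced by $\gamma_b(D)Z$. Then
\[
\|(\mathcal IT_b[Z]F_b)_b\|_{W(I)}\lesssim(\log N)^2(\tau K_0)^{1/4}\|Z\|_{W(I)}\|(F_b)_b\|_{W(I)}.
\]
\end{lemma}

\begin{proof}
We may assume that $Z$ and $(F_b)$ are modulated free waves of norm $1$. By \eqref{bilfree} and \eqref{duh}, the left side is $O(\tau^{1/2}M(M'/\Lambda_M)^{1/2})$.

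For a second bound, apply Lemma \ref{lem:LW} and duality to the inner norm in \eqref{duh} when $|\sigma|\leqslant N^{1000}$. For larger $\sigma$ use the $L^2$ bound. This gives $O((\log N)^2M^{1-\beta}(M'M)^{-1/2})$. The geometric mean of the two bounds is at most $(\log N)^2\tau^{1/4}M^{(5-2\alpha)/4}$, and $5-2\alpha\geqslant0$.
\end{proof}

For a sector $b$ of frequency $M$, split $T_b=T_b^{\rm lo}+T_b^{\rm hi}$ according to whether the frequency of the potential is below or above $(\tau\Lambda_M^2)^{-1}$. Bernstein's inequality gives $\|T_b^{\rm lo}\|_{L^2\to L^2}\lesssim\tau^{-1}M\Lambda_M^{-3/2}\leqslant\tau^{-1}$.

\begin{proposition}\label{prop:local}
Let $Q$ be good for $a$. Let $\chi$ be adapted to a cell $Q'$ with the same $I$ and at distance at most $10N^\eps$ from $Q$. Let $f$ be a homogeneous wave that either lies in the sector $a$, or has sectors in $\mathcal F_a$ and frequency $M\geqslant(\tau\Lambda_{N_a}^2)^{-1}$. Then
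\begin{equation}\label{local}
\|\chi f\|_{W(I)}\lesssim m_f(Q')^{1/2}.
\end{equation}
If $f=S_a(t)g$, then also
\begin{equation}\label{local2}
\|\mathcal IT_a^{\rm hi}(\chi f)\|_{W(I)}\les\big((\tau K_0)^{1/4}\mu_a(Q)^{1/2}+N^{-100}\big)m_f(Q')^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
We argue by upward induction on the frequency $M$ of $f$, ending with the sector $a$. At frequency $M$ we allow distances up to $(10+j)N^\eps$, where $j=O(\log N)$ is the number of frequencies in $(M,N_a]$. The constant in \eqref{local} will not grow during the induction.

Write $m=m_f(Q')$. Choose $t_0\in I$ at which the inner integral in the definition of $m$ is at most $m$. We call a term \emph{harmless} if its norm in $L^2(I\times\R^2)$, or in the $\ell^2$-valued version of this space, is $O(\tau^{-1/2}m^{1/2})$. By \eqref{duh}, such a source contributes $O(m^{1/2})$ to the $W(I)$ norm. We have
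\begin{equation}\label{loceq}
(\partial_t-i\omega(D))(\chi f)=[\chi,i\omega(D)]f+\chi\sum_bA_bT_bf_b.
\end{equation}
The commutator has the form $i\xi^{-1}(2\chi'\partial_y+\chi'')f$. It is harmless, because the slopes are $O(\Lambda)$ and $(M\Lambda)^{-1}\lesssim\tau\Lambda$.

\emph{Case $\rho_M>\tau\Lambda$.} By \eqref{kernel} and \eqref{orth}, the square of the norm of the last term in \eqref{loceq} is
\[
\lesssim M^{2\alpha+2}\frac{\rho_M}\Lambda\,m\lesssim M^{\alpha+1}m\lesssim\frac\Lambda{\rho_M}\,m\leqslant\tau^{-1}m.
\]
So this term is harmless too, and \eqref{local} follows.

\emph{Case $\rho_M\leqslant\tau\Lambda$.} We first estimate the vector $(\chi f_b)_b$. It solves
\[
(\partial_t-i\omega(D))(\chi f_b)=T_b^{\rm hi}(\chi f_b)+T_b^{\rm lo}(\chi f_b)+[\chi,T_b]f_b+[\chi,i\omega(D)]f_b.
\]
The last three terms are harmless. For $[\chi,T_b]$ this follows from \eqref{kernel}, since $M^{\alpha+1}\rho_M/(\tau\Lambda)\lesssim\tau^{-1}$.

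We have $T_b^{\rm hi}=\sum_{M'}T_b[Z_{M'}]$, where $(\tau\Lambda_M^2)^{-1}\leqslant M'\leqslant cM$. Let $\tilde\chi$ be the sum of $\phi_{Q''}^4$ over the cells $Q''$ with the same $I$ and within distance $N^\eps$ of $Q'$. At frequency $M'$, the kernel of $\gamma_b(D)$ decays rapidly in $y$ at the scale $(M'\Lambda_M)^{-1}\lesssim\tau\Lambda$. So do the kernel of $\tilde P_b$ and the function $\chi$. Therefore $T_b[(1-\tilde\chi)Z_{M'}](\chi f_b)$ is $N^{-200}$ times a harmless term.

The induction hypothesis applies to $\phi_{Q''}^4Z_{M'}^\sigma$ and gives
\[
\sum_{M'}\|\tilde\chi Z_{M'}\|_{W(I)}\les\mu_a(Q)^{1/2}.
\]
By Lemma \ref{lem:pert},
\begin{equation}\label{absorb}
\|(\mathcal IT_b^{\rm hi}(\chi f_b))_b\|_{W(I)}\les(\tau K_0)^{1/4}\mu_a(Q)^{1/2}\|(\chi f_b)_b\|_{W(I)}+N^{-100}m^{1/2}.
\end{equation}
Since $Q$ is good, the first coefficient is $O(N^{-\delta/2+C\eps})$, which is at most $\frac12$ for $N\geqslant N_0$. The norm on the right is finite, because the Fourier supports are bounded. We absorb it and obtain $\|(\chi f_b)_b\|_{W(I)}\lesssim m^{1/2}$. Together with \eqref{absorb}, this also proves \eqref{local2}.

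Finally, in \eqref{loceq} write $\chi A_bT_bf_b=A_bT_b(\chi f_b)+[\chi,A_bT_b]f_b$. The commutators are harmless as before, and the other terms have just been estimated. Their Fourier supports have bounded overlap in $b$, because $(\tau\Lambda)^{-1}\leqslant\rho_M^{-1}$. This proves \eqref{local}.
\end{proof}

\subsection{The stopping time argument}
Fix at most three sectors $a_i$ as above. Call a cell \emph{good} if it is good for all of them, and \emph{bad} otherwise. Let $\tau_0\in[\frac1{2K},\frac1K]$ be a power of $2$. For $\tau_k=2^{-k}\tau_0$, let $\mathcal G_k$ be the dyadic grid of $\tau_k$-cells in $[-4,4]\times\R$. Stop at the first $k=k_*$ with $\tau_k\leqslant N^{-3\delta}/K_0$. By \eqref{mu}, all cells in $\mathcal G_{k_*}$ are good. For $k\leqslant k_*$ we have $\tau_k\geqslant\tau_*$ and, by \eqref{numer},
\begin{equation}\label{resol}
\tau_k\Lambda^2M_0\gtrsim N^\delta.
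\end{equation}

Let $B_k$ be the sum of $\mathbf 1_I\phi_Q^4$ over the bad cells in $\mathcal G_k$, and put $B^k=B_0\cdots B_{k-1}$ with $B^0=1$. Since $B_{k_*}=0$, we have $1=\sum_k(1-B_k)B^k$. For $Q\in\mathcal G_k$, the function $B^k$ does not depend on $t\in I$. It takes values in $[0,1]$ and has Fourier support in $|\eta|\lesssim(\tau_k\Lambda)^{-1}$. So $\phi_Q^2B^k$ is adapted to $Q$.

Let $\mathcal S_0^i$ be the set of good cells in $\mathcal G_0$. For $k\geqslant1$, let $\mathcal S_k^i$ be the set of good cells in $\mathcal G_k$ that lie within distance $N^\eps$ of a cell in $\mathcal G_{k-1}$ that is bad for $a_i$ and whose time interval contains $I$. Put $\mathcal S_k=\bigcup_i\mathcal S_k^i$. On the remaining good cells, $\phi_QB_{k-1}$ is $O(N^{-200})$. Hence
\begin{equation}\label{partition}
1=\sum_{k\leqslant k_*}\sum_{Q\in\mathcal S_k}\mathbf 1_I\phi_Q^4B^k+O(N^{-100})\qquad\text{for }|t|\leqslant4.
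\end{equation}
For homogeneous $\psi$ in the sector $a_i$ we have
\begin{equation}\label{count}
\sum_{Q\in\mathcal S_k^i}m_\psi(Q)\les K\|\psi\|^2.
\end{equation}
For $k=0$ this is \eqref{m1}. For $k\geqslant1$ it follows from \eqref{bad} at level $k-1$. In the applications below, the error in \eqref{partition} is negligible by Bernstein's inequality.

\begin{proposition}\label{prop:L4}
A wave $\psi$ in a single sector of frequency $N$ satisfies
\[
\|\psi\|^2_{L^4_{t,z}}\les K^{1/2}(N/\Lambda)^{1/2}\|\psi\|^2.
\]
\end{proposition}

\begin{proof}
Let $\psi$ be homogeneous of norm $1$. By \eqref{partition}, \eqref{L4free} and \eqref{local}, the integral of $|\psi|^4$ over $|t|\leqslant4$ is $\lesssim(N/\Lambda)\big(1+\sum_k\sum_{\mathcal S_k}m_\psi(Q)^2\big)$. Now use \eqref{m1}, \eqref{count} and \eqref{super}.
\end{proof}

\begin{proposition}\label{prop:res}
Let $f_2,f_3$ be waves in single sectors $a_2,a_3$, with $N_{a_2}=N$. Let $f_1$ be a wave of frequency $M\leqslant N_{a_2},N_{a_3}$ whose sectors meet the support of $\gamma_{a_2}$. Then
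\[
\Big|\int f_1f_2f_3\,dz\,dt\Big|\les N^{-\delta}(MN)^{-1/2}\prod_i\|f_i\|.
\]
\end{proposition}

\begin{proof}
Note that $N^{-\delta}=K^{1/2}N^{-\beta}$. If $M\leqslant M_0$, Corollary \ref{cor:bil} gives the bound $(M/\Lambda)^{1/2}$, which suffices by the definition of $M_0$.

Let $M>M_0$, and work in the frame $\lambda_{a_2}=0$. By \eqref{super} we may take homogeneous waves of norm $1$, insert a factor $e^{it\sigma}$, and integrate over $|t|\leqslant4$. By \eqref{slopes}, the integral vanishes unless $N_{a_3}\sim N$ and $|\lambda_{a_3}|\lesssim(M/(c_0N)+\theta)\Lambda$, with a constant depending only on $\alpha$. We choose the sectors for the stopping time argument as follows.
\begin{itemize}
\item If $M\leqslant cN$, take $a_2$ and $a_3$. The sectors of $f_1$ belong to $\mathcal F_{a_2}$. Both pairs $(f_1,f_2)$ and $(f_1,f_3)$ satisfy (y).
\item If $M>cN$, then $f_1$ has $O(1)$ sectors, and we may assume that it has just one, $a_1$. Take $a_1,a_2,a_3$. By \eqref{slopes}, all three pairs satisfy (y), unless the integral vanishes.
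\end{itemize}
In either case, for each chosen sector $a_i$ the two \emph{other} waves $f_j,f_l$ satisfy \eqref{m2}.

Insert \eqref{partition}. On a cell $Q\in\mathcal S_k$, the integrand is $e^{it\sigma}(\phi_Q^2B^kf_1)(\phi_Qf_2)(\phi_Qf_3)$. By \eqref{resol}, the cutoffs change the slopes by $O(N^{-\delta}\Lambda)$. So Lemma \ref{lem:LW} and \eqref{local} bound the contribution of $Q$ by
\[
\log N\cdot N^{-\beta}(MN)^{-1/2}\big(m_{f_1}m_{f_2}m_{f_3}\big)(Q)^{1/2}.
\]
By the Cauchy--Schwarz inequality, \eqref{count} and \eqref{m2},
\[
\sum_{\mathcal S_k^i}(m_{f_1}m_{f_2}m_{f_3})^{1/2}\leqslant\Big(\sum_{\mathcal S_k^i}m_{f_i}\Big)^{1/2}\Big(\sum_{\mathcal G_k}m_{f_j}m_{f_l}\Big)^{1/2}\les K^{1/2}.
\]
There are $O(\log N)$ levels $k$, and the proof is complete.
\end{proof}

\subsection{High modulations}
For a wave $f$ put $\mathfrak q_L(f)=\big(\sum_b\|(A_bf_b)^{\geqslant L}\|^2_{L^2_{t,z}}\big)^{1/2}$.

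\begin{proposition}\label{prop:mod}
Let $f$ be a wave of frequency $N$. If $N\geqslant N_0$, then $\mathfrak q_L(f)\les(K/L)^{1/2}\|f\|$ for all $L>0$. For arbitrary $N$, we have $\mathfrak q_L(f)\lesssim L^{-1/2}\|f\|$ if $L\gtrsim N^{\alpha+1}$.
\end{proposition}

\begin{proof}
Put $D_hf(t)=f(t+h)-U(h)f(t)$. By \eqref{modproj}, it suffices to bound $\|D_hf\|^2_{L^2}$ by $N^{C\eps}|h|K$ and by $|h|+h^2N^{\alpha+1}$, respectively. We may treat one sector $a$ at a time, in its own frame, and take $h>0$. We have
\[
D_h(S_ag)=S_a(t+h)\big(g(t+h)-g(t)\big)+\big(S_a(t+h)-U(h)S_a(t)\big)g(t).
\]
The first term has norm $O(h^{1/2}\|g\|_{H^{1/2+\eps}})$. The second vanishes if $N<1$. Otherwise, Fourier inversion of $g$ reduces it to $D_h\psi$ on $|t|\leqslant4$, where $\psi=S_a(t)g$ and $g$ is constant with norm $1$.

By Corollary \ref{cor:bil}, the part of $T_a\psi$ that comes from potentials of frequency at most $M$ has $L^2_{t,z}$ norm $O(N(M/\Lambda)^{1/2})$. Taking $M=N$ gives $\|D_h\psi\|^2_{L^2}\lesssim h^2/\tau_*$. Since $1/\tau_*\leqslant N^{\alpha+1}$, this proves the second bound. It also proves the first one for $h\leqslant\tau_*$. For $h\geqslant1/K$ the first bound is trivial.

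Let $\tau_*\leqslant h=\tau\leqslant1/K$. Take a grid with time intervals $I_n=[t_n,t_n+\tau]$. It suffices to show that $\sum_n\|d_n\|^2_{L^2}\les K$ for $d_n=D_\tau\psi(t_n)$, since we can then integrate over the position of the grid. By Duhamel's formula, $d_n=d_n^{\rm lo}+d_n^{\rm hi}$, where the two parts come from $T_a^{\rm lo}\psi$ and $T_a^{\rm hi}\psi$. Taking $M=(\tau\Lambda^2)^{-1}$ above gives $\sum_n\|d_n^{\rm lo}\|^2_{L^2}\lesssim N^2\Lambda^{-3}\leqslant1$.

Let $Q=I_n\times J$. If $Q$ is bad, we simply use $\|\phi_Qd_n\|^2_{L^2}\lesssim m_\psi(Q)$. If $Q$ is good, we use that $U$ and $T_a^{\rm hi}$ are bounded for the weight $\varpi_Q^p$, the latter with norm $O(N^{\alpha+1})$. So in $\phi_Qd_n^{\rm hi}$ we may replace $\psi$ by the sum of $\phi_{Q'}^4\psi$ over the cells $Q'$ within distance $N^\eps$ of $Q$, with an error $O(N^{-100}m_\psi(Q)^{1/2})$. Then \eqref{local2} gives
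\[
\|\phi_Qd_n^{\rm hi}\|^2_{L^2}\les\big((\tau K_0)^{1/2}\mu_a(Q)+N^{-200}\big)m_\psi(Q).
\]
We sum over $Q$ using \eqref{m1}, \eqref{mu} and \eqref{bad}. The result is $\les K$.
\end{proof}

\section{Quasilinear well-posedness}\label{sec:wp}

\subsection{Bilinear and trilinear estimates}
We record that $K^{1/2}(N/\Lambda)^{1/2}=\Lambda N^{-1/2-\delta}$.

\begin{proposition}\label{prop:bil}
Let $f,g$ be waves of frequencies $M\leqslant N$, with $N\geqslant1$. Then
\[
\|fg\|_{L^2_{t,z}}\les K^{1/2}(M/\Lambda)^{1/2}\|f\|\|g\|.
\]
The factor $K^{1/2}$ can be omitted if $M\leqslant cN$. Suppose that all slopes lie in an interval of length $O(d)$, with $d\geqslant\Lambda$, and that $L\gtrsim Md^2$. Then the same bounds hold with $f^{<L}$ in place of $f$, or $g^{<L}$ in place of $g$, or both.
\end{proposition}

\begin{proof}
Sort the pairs of sectors $(b,a)$ by the dyadic size $d'$ of $|\lambda_b-\lambda_a|$. All pairs with $|\lambda_b-\lambda_a|\leqslant c_0\Lambda$ form one class, for which we put $d'=\Lambda$. By \eqref{bilfree} and \eqref{crude}, the pairs with $d'\geqslant N^{100}$ contribute $O(N^{-10}M^{1/2})$ in total.

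There are $O(\log N)$ other classes. Fix one, and for each $a$ let $f^{(a)}$ be the corresponding part of $f$. Corollary \ref{cor:bil} gives $\|f^{(a)}g_a\|_{L^2}\lesssim(M/d')^{1/2}\|f^{(a)}\|\|g_a\|$, unless we are in the first class and $M>cN$. Each sector of $f$ occurs for $O(d'/\Lambda)$ values of $a$. So the sum over $a$ is $O((M/\Lambda)^{1/2}\|f\|\|g\|)$.

In the excluded case $f^{(a)}$ has $O(1)$ sectors, and we use Proposition \ref{prop:L4}. For bounded $N$ we use \eqref{crude} and \eqref{L4free} instead. Here $L\gtrsim N^{\alpha+1}$, so in the frame $\lambda_a=0$ the projection \eqref{modproj} is an average of space-time translations with bounded total mass. It is therefore bounded on $L^4$.
\end{proof}

Let $f_1,f_2,f_3$ be waves of frequencies $M\leqslant N_2,N_3$, where $N=N_2$ is large. Let $f_{2,a}$ be the components of $f_2$. We write $\int f_1f_2f_3=I_{\rm res}+I_{\rm nr}$, where
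\[
I_{\rm res}=\sum_a\int\gamma_a(D)f_1\cdot f_{2,a}f_3,\qquad I_{\rm nr}=\sum_a\int(1-\gamma_a(D))f_1\cdot f_{2,a}f_3.
\]

\begin{proposition}\label{prop:tri}
We have $|I_{\rm res}|+|I_{\rm nr}|\les N^{-\delta}(MN)^{-1/2}\prod_i\|f_i\|$. More precisely, with $d$ running over $2^j\Lambda$, $j\geqslant0$, and with $L\sim Md^2$,
\begin{equation}\label{nr}
|I_{\rm nr}|\les\sum_d\Big(\frac d\Lambda\Big)^{1/2}\Big(\Lambda N^{-1/2-\delta}\mathfrak q_L(f_1)+\frac\Lambda dN^{-1-\delta}\|f_1\|\Big)\|f_2\|\|f_3\|.
\end{equation}
\end{proposition}

\begin{proof}
In $I_{\rm res}$, each $a$ interacts with $O(1)$ sectors of $f_3$, and conversely. So Proposition \ref{prop:res} and the Cauchy--Schwarz inequality give the bound.

For $I_{\rm nr}$, split $1-\gamma_a$ smoothly. One piece lives on $|\lambda-\lambda_a|\leqslant2c_0\Lambda$, and for it we put $d=\Lambda$. The others live on $|\lambda-\lambda_a|\sim d$ and on $|\lambda-\lambda_a|\geqslant\Lambda/(2c_0)$. Fix $a$ and one piece. By \eqref{slopes} we may restrict $f_3$ to slopes $\lambda_a+O(d)$. By \eqref{Omega} and the smallness of $c_0$, we have $|\Omega|\gtrsim Md^2$.

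Let $L$ be a small multiple of $Md^2$, so that $\int f_1^{<L}f_2^{<L}f_3^{<L}=0$ for the restricted factors. The integral is then at most
\[
\|f_1^{\geqslant L}\|_{L^2}\|f_2f_3\|_{L^2}+\|f_2^{\geqslant L}\|_{L^2}\|f_1^{<L}f_3\|_{L^2}+\|f_3^{\geqslant L}\|_{L^2}\|f_1^{<L}f_2^{<L}\|_{L^2}.
\]
Proposition \ref{prop:bil} bounds the product in the first term by $\Lambda N^{-1/2-\delta}$ times the norms. In the other two terms, apply Propositions \ref{prop:mod} and \ref{prop:bil}. The factor $K^{1/2}$ appears only once, because the bilinear estimate needs it only if $M\sim N$, and then $L\gtrsim N^{\alpha+1}$. These terms therefore carry the constant
\[
L^{-1/2}K^{1/2}(M/\Lambda)^{1/2}\sim(\Lambda/d)N^{-1-\delta}.
\]
Each sector of $f_3$ occurs for $O(d/\Lambda)$ values of $a$, so summing over $a$ costs $(d/\Lambda)^{1/2}$. This proves \eqref{nr}.

Finally $L\gtrsim M^{\alpha+1}$, so Proposition \ref{prop:mod} gives $\mathfrak q_L(f_1)\lesssim M^{-1/2}d^{-1}\|f_1\|$. The sum over $d$ converges and gives the first assertion.
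\end{proof}

\subsection{Estimates for the nonlinearity}
For a family $(G_a)$ with $N_a=N$, write
\[
\|(G_a)\|^2_{\mathcal N}=\sum_a\|\mathbf 1_{[0,T]}S_a^{-1}G_a\|^2_{H^{-\frac12+\eps}(\R;L^2)}.
\]
We use the following observation. Suppose that the $G_a$ vanish for $|t|\geqslant2$, and that their pairing with any wave $\sum S_ag_a$ of norm $1$ is at most $B$. Suppose also that $\|(G_a)\|_{\ell^2L^2}\lesssim N_{\max}^CB$, where $N_{\max}$ is the largest frequency involved. Then
\begin{equation}\label{interp}
\|(G_a)\|_{\mathcal N}\lesssim N_{\max}^{C'\eps}B.
\end{equation}
Indeed, we interpolate between $H^{-\frac12-\eps}$ and $L^2$, and then use that multiplication by $\mathbf 1_{[0,T]}$ is bounded on $H^{-\frac12+\eps}$.

Let $f,g$ be waves of frequencies $N_1,N_2$. Let $M$ and $N$ be the least and the greatest of $N_1,N_2,N_3$. For large $N$, Propositions \ref{prop:bil} and \ref{prop:tri} and \eqref{interp} give
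\begin{equation}\label{generic}
\big\|(P_a\partial_x(fg))_{N_a=N_3}\big\|_{\mathcal N}\les N_3\min\big(N^{-\delta}(MN)^{-1/2},N^{3/2}\big)\|f\|\|g\|.
\end{equation}
This also holds with $U$ in place of $S_a$ in the norm $\mathcal N$, since free waves were allowed throughout. For $N\lesssim N_0$, \eqref{crude} and \eqref{str} give instead the constant $N_3(N_1N_2)^{3/8}$.

The estimate \eqref{generic} fails to compensate for the derivative when $u$ has low frequency and the output has high frequency. The resonant part of this interaction was put into $T_a$. For the rest we need the following improvement of Proposition \ref{prop:mod} for the solution itself.

\begin{lemma}\label{lem:imp}
Let $N\geqslant N_0$, $K/\Lambda^2\leqslant M\leqslant cN$, $d\geqslant\Lambda$ and $L\sim Md^2$. Then
\[
\mathfrak q_L(u_M)\les d^{-1}N^{-1/2-\delta}\|u\|_Y.
\]
\end{lemma}

\begin{proof}
We use \eqref{ext} with $F=\frac12\partial_x(u^2)$. The free part contributes $O(L^{-p}\|u\|_Y)$. This suffices, since $L\gtrsim K(d/\Lambda)^2$.

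By Proposition \ref{prop:bil}, the products of two frequencies $\lesssim N$ give a source with $L^2_{t,z}$ norm $\les M\Lambda N^{-1/2-\delta}\|u\|_Y^2$. Its Duhamel term is bounded in $X^{0,1}$, so we gain a factor $L^{-1}$. This is acceptable, since $M\Lambda/L\lesssim d^{-1}$.

The remaining products have two comparable frequencies $N'\gtrsim N$. Summing the free version of \eqref{generic} over $N'$, we see that this source has $X^{0,-\frac12+\eps}$ norm $\les(M/N)^{1/2}N^{-\delta}\|u\|_Y^2$. Here we gain $L^{-1/2}\sim M^{-1/2}d^{-1}$, which is again acceptable.
\end{proof}

\begin{lemma}\label{lem:para}
Let $N\geqslant N_0$, and let $f$ be $u$ or a smooth solution of \eqref{lineq}. For the sectors with $N_a=N$,
\[
\Big\|\Big(P_a\partial_x\Big(\sum_{M\leqslant cN}P_Mu\cdot f\Big)-T_aP_af\Big)_a\Big\|_{\mathcal N}\les N^{-\delta}\|u\|_Y\sum_{N'\sim N}\|f\|_{Y_{N'}}.
\]
\end{lemma}

\begin{proof}
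Replace $u$ and $f$ by their extensions \eqref{ext}, and drop the factor $\mathbf 1_{[0,T]}$ in $T_a$. Only frequencies $N'\sim N$ of $f$ contribute. The frequencies $M<K/\Lambda^2$ do not occur in $T_a$. For them, Proposition \ref{prop:bil} gives the $L^2$ constant $N(M/\Lambda)^{1/2}=N^{-\delta}(M\Lambda^2/K)^{1/2}$, which we can sum.

There are $O(\log N)$ other frequencies $M$. For each of them the $\ell^2L^2$ norm is polynomially bounded in $N$. So by \eqref{interp} it suffices to pair with a wave $\varphi=\sum\varphi_a$ of norm $1$.

The part with $(1-\gamma_a(D))u_M$ gives $NI_{\rm nr}$, where $f_1=u_M$ and $f_2$ is obtained from $\bar\varphi$ by adapted multipliers. By \eqref{nr} and Lemma \ref{lem:imp}, its constant is
\[
\les N\sum_d(\Lambda/d)^{1/2}\big(N^{-1-2\delta}+N^{-1-\delta}\big)\lesssim N^{-\delta}.
\]

Now let $V=\gamma_a(D)u_M$. What remains is
\[
P_a\partial_x(Vf)-\tilde P_a\big(V\partial_x+\tfrac12\partial_xV\big)P_af=\tilde P_a\big([P_a\partial_x,V]f-\tfrac12(\partial_xV)P_af\big).
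\]
In the frame $\lambda_a=0$, let $k$ be the kernel of $P_a\partial_x$, so that $|k|\lesssim Nk_a$. Then
\[
[P_a\partial_x,V]f(z)=-\int_0^1\int k(z')\,(z'\cdot\nabla V)(z-sz')\,f(z-z')\,dz'ds.
\]
The functions $M^{-1}\partial_xV$ and $(M\Lambda)^{-1}\partial_yV$ are waves. Translation by $z'$ or $sz'$ changes the adapted multipliers of the relevant sectors, with bounds that grow polynomially in $(Nx',N\Lambda y')$. So the pairing with $\varphi_a$ is $M$ times a rapidly convergent average of integrals covered by Proposition \ref{prop:res}. We sum over $a$ as for $I_{\rm res}$. The resulting constant is $\les N^{-\delta}(M/N)^{1/2}$.
\end{proof}

Call a weight $\w\geqslant1$ \emph{admissible} if it is nondecreasing and $\w(2N)\leqslant2^{s+3}\w(N)$.

\begin{proposition}\label{prop:apriori}
Assume that $\|u\|_Y\leqslant1$. For admissible $\w$,
\begin{equation}\label{ap1}
\|u\|_{Y^\w}\lesssim\|\w(D_x)u_0\|_{L^2}+\|u\|_Y\|u\|_{Y^\w}.
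\end{equation}
If $w$ is a smooth solution of \eqref{lineq} and $\w(N)=N^{-1/2}$, then
\begin{equation}\label{ap2}
\|w\|_{Y^\w}\lesssim\|w(0)\|_*+\|u\|_Y\|w\|_{Y^\w}.
\end{equation}
\end{proposition}

\begin{proof}
Let $N_3$ be the output frequency, and let $N_1,N_2$ be the input frequencies, with $N_1$ belonging to $u$. Define $M$ and $N$ as in \eqref{generic}. We show that each triple contributes a coefficient times the product of the weighted norms, and that these coefficients are summable.

For $N_3<N_0$, the term $T_aP_af$ is estimated directly by Bernstein's inequality. The triples with $N\lesssim N_0$ are summable by the bound stated after \eqref{generic}.

For $N_3\geqslant N_0$, Lemma \ref{lem:para} covers $T_aP_af$ together with all terms with $N_1\leqslant cN_3$. In \eqref{ap1} there are two symmetric groups of such terms, which cancels the factor $\frac12$ in $\frac12\partial_x(u^2)$. The coefficient is $\les N_3^{-\delta}$.

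In all other terms $N$ is large and $N_1\gtrsim N_3$. For \eqref{ap1}, both inputs are $\gtrsim N_3$. Then $M\sim N_3$, and \eqref{generic} gives the coefficient $\les N^{-\delta}(N_3/N)^{1/2}$. For \eqref{ap2} we have $N_2N_3\lesssim MN$. Multiplying \eqref{generic} by $(N_2/N_3)^{1/2}$, we get the coefficient $\les\min(N^{-\delta},M^{1/2}N^2)$. Both coefficients are summable over $M\leqslant N$ and $N\geqslant1$, since $\eps\ll\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:end}
\emph{A priori estimates.} Let $u$ be a smooth solution on $[0,T]$, with $T\leqslant1$ and $\|u_0\|_{L^2}\leqslant\eps_0$. The sources $G_a$ are square integrable in $t$ and square summable in $a$, with any of our weights. The flows $S_a(t)$ for $t\in[0,T]$ do not depend on $T$. So the norms $\|u\|_{Y^\w}$ are finite and continuous in $T$, and $\|u\|_Y\lesssim\eps_0$ for small $T$.

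By \eqref{ap1} with $\w=1$ and a continuity argument, $\|u\|_Y\lesssim\eps_0$ on the whole interval. This closes the bootstrap. We can now absorb the last terms in \eqref{ap1} and \eqref{ap2}, and obtain
\[
\|\w(D_x)u(t)\|_{L^2}\lesssim\|\w(D_x)u_0\|_{L^2},\qquad\|w(t)\|_*\lesssim\|w(0)\|_*
\]
for admissible $\w$. The choice $\w=\la N\ra^3$ shows that the solution exists on $[0,1]$.

For general smooth data with $\|u_0\|_{L^2}\leqslant R$, the scaling \eqref{scaling} gives the same conclusions on a time interval that depends only on $R$. Here we use that $\beta>0$ and that the class of admissible weights is invariant under dilations. By conservation of the $L^2$ norm and time reversal, the solution is global and
\begin{equation}\label{global}
\|\w(D_x)u(t)\|_{L^2}\leqslant Ce^{C|t|}\|\w(D_x)u_0\|_{L^2},\qquad\|w(t)\|_*\leqslant Ce^{C|t|}\|w(0)\|_*.
\end{equation}
Integrating the second bound along the segment from $u_0$ to $v_0$ proves \eqref{lip} for smooth data.

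\emph{Continuity of the data-to-solution map.} For $u_0\in H^{s,0}$, let $u^n$ be the smooth solution with data $\mathbf 1_{|\xi|\leqslant n}(D)u_0$. Let $u_0$ range over a compact subset of $H^{s,0}$, and let $|t|\leqslant T$. By \eqref{lip},
\[
\|u^n(t)-u^{n'}(t)\|_*\lesssim n^{-1/2}\qquad(n'\geqslant n).
\]
By compactness there is an admissible $\w$ with $\w(N)/N^s\to\infty$ for which $\|\w(D_x)u_0\|_{L^2}$ is bounded on the set. By \eqref{global}, the high-frequency tails of $u^n(t)$ in $H^{s,0}$ are then uniformly small. Hence $u^n$ converges in $C([-T,T];H^{s,0})$, uniformly on compact sets of data.

Each map $u_0\mapsto u^n$ is continuous by Section \ref{sec:lin}, so the limit map is continuous. By \eqref{lip} it agrees with the smooth flow on $H^{\infty,0}$. It is the only continuous extension, since $H^{\infty,0}$ is dense. The convergence in $C_tL^2$ lets us pass to the limit in the conservation law and in Duhamel's formula, the latter in the sense of distributions. The two estimates of the theorem follow from those for $u^n$ by Fatou's lemma. \qed

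\begin{thebibliography}{99}

\bibitem{BHT} I.~Bejenaru, S.~Herr, and D.~Tataru. A convolution estimate for two-dimensional hypersurfaces. \emph{Rev. Mat. Iberoam.} 26 (2010), 707--728.

\bibitem{BCW} J.~Bennett, A.~Carbery, and J.~Wright. A non-linear generalisation of the Loomis--Whitney inequality and applications. \emph{Math. Res. Lett.} 12 (2005), 443--457.

\bibitem{Bo} J.~Bourgain. On the Cauchy problem for the Kadomtsev--Petviashvili equation. \emph{Geom. Funct. Anal.} 3 (1993), 315--341.

\bibitem{FS} A.~S. Fokas and P.~M. Santini. Dromions and a boundary value problem for the Davey--Stewartson I equation. \emph{Physica D} 44 (1990), 99--130.

\bibitem{Guo} Z.~Guo. Remark on the low regularity well-posedness of the KP-I equation. arXiv:2408.14932.

\bibitem{GM} Z.~Guo and L.~Molinet. On the well-posedness of the KP-I equation. arXiv:2404.12364.

\bibitem{GPW} Z.~Guo, L.~Peng, and B.~Wang. On the local regularity of the KP-I equation in anisotropic Sobolev space. \emph{J. Math. Pures Appl.} 94 (2010), 414--432.

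\bibitem{Ha} M.~Hadac. Well-posedness for the Kadomtsev--Petviashvili II equation and generalisations. \emph{Trans. Amer. Math. Soc.} 360 (2008), 6555--6572.

\bibitem{IT1} M.~Ifrim and D.~Tataru. Global solutions for 1D cubic dispersive equations, Part III: the quasilinear Schr\"odinger flow. arXiv:2306.00570.

\bibitem{IT2} M.~Ifrim and D.~Tataru. Global solutions for cubic quasilinear Schr\"odinger flows in two and higher dimensions. arXiv:2404.09970.

\bibitem{IKT} A.~D. Ionescu, C.~E. Kenig, and D.~Tataru. Global well-posedness of the KP-I initial-value problem in the energy space. \emph{Invent. Math.} 173 (2008), 265--304.

\bibitem{KSS} S.~Kinoshita, A.~Sanwal, and R.~Schippa. Improved well-posedness for quasilinear and sharp local well-posedness for semilinear KP-I equations. arXiv:2408.16348.

\bibitem{KS} S.~Kinoshita and R.~Schippa. Loomis--Whitney-type inequalities and low regularity well-posedness of the periodic Zakharov--Kuznetsov equation. \emph{J. Funct. Anal.} 280 (2021), 108904.

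\bibitem{KT} H.~Koch and N.~Tzvetkov. On finite energy solutions of the KP-I equation. \emph{Math. Z.} 258 (2008), 55--68.

\bibitem{LPS} F.~Linares, D.~Pilod, and J.-C. Saut. The Cauchy problem for the fractional Kadomtsev--Petviashvili equations. \emph{SIAM J. Math. Anal.} 50 (2018), 3172--3209.

\bibitem{MST02} L.~Molinet, J.-C. Saut, and N.~Tzvetkov. Well-posedness and ill-posedness results for the Kadomtsev--Petviashvili-I equation. \emph{Duke Math. J.} 115 (2002), 353--384.

\bibitem{MST07} L.~Molinet, J.-C. Saut, and N.~Tzvetkov. Global well-posedness for the KP-I equation on the background of a non-localized solution. \emph{Comm. Math. Phys.} 272 (2007), 775--810.

\bibitem{PV} F.~Planchon and L.~Vega. Bilinear virial identities and applications. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009), 261--290.

\bibitem{SS} A.~Sanwal and R.~Schippa. Low regularity well-posedness for KP-I equations: the dispersion-generalized case. \emph{Nonlinearity} 36 (2023), 4342--4383.

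\bibitem{Tao} T.~Tao. \emph{Nonlinear dispersive equations}. CBMS Regional Conference Series in Mathematics 106, Amer. Math. Soc., 2006.

\bibitem{Ta} D.~Tataru. Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III. \emph{J. Amer. Math. Soc.} 15 (2002), 419--442.

\end{thebibliography}
\end{document}
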